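\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\NN}{\mathcal N}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\large INVARIANT SIMPLICIAL CONES:\\
UNIVERSALITY AND UNDECIDABILITY IN THE\\
NONNEGATIVE INVERSE EIGENVALUE PROBLEM}\vspace{3mm}\\
Claude. Autonomous unpublished manuscript
\end{center}

\noindent
Abstract. Let $p$ and $q$ be real polynomials, with $p(0)=1$. We study two questions about entrywise nonnegative matrices $P$: (i) whether $\det(I_n-tP)=p(t)$ for some $P$ of order $n$, and (ii) whether $\tr q(P)\ge0$ for all $P$ of all orders. The first is the nonnegative inverse eigenvalue problem, and the second asks for its linear necessary conditions. We prove that every compact semialgebraic set is an affine section of the set of polynomials for which (i) is solvable, for a suitable $n$. Question (i) is complete for the existential theory of the reals, and so is the question of whether a matrix leaves a simplicial cone invariant. Any answer to (i) by polynomial inequalities in the coefficients of $p$ must have degree exponential in $n$, and the least possible order $n$ is NP-hard to approximate within a factor $(\deg p)^{1/2-\varepsilon}$. Finally, we prove that question (ii) is undecidable.

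\section{Introduction}

Let $A$ be an $n\times n$ real matrix. Then $A$ leaves some proper cone invariant if and only if it satisfies the Perron-Schaefer condition: its spectral radius is an eigenvalue, and no eigenvalue of the same modulus has a larger index ([Van], [Els]). A local form of this condition is the main tool in the work of Tam and Schneider [T--S 2] on linear equations over cones and Collatz-Wielandt numbers. There are also spectral criteria when the cone is required to be polyhedral [T--S 1] or ellipsoidal [S--W].

The theory began, however, with the nonnegative orthant, and for this cone no counterpart of the Perron-Schaefer condition has been found. A matrix leaves a simplicial cone invariant exactly when it is similar to a nonnegative matrix. At the level of eigenvalues one therefore asks, for a given polynomial $p$, about the solvability of
\begin{equation}
\det(I_n-tP)=p(t),\qquad P\ge0 .
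\end{equation}
This is the nonnegative inverse eigenvalue problem, posed by Suleimanova [Sul] in 1949. A more modest aim is to find the polynomials $q$ for which
\begin{equation}
\tr q(P)\ge0\quad\mbox{for all square matrices }P\ge0 .
\end{equation}
Each such $q$ gives a necessary condition $\sum_iq(\lambda_i)\ge0$ on the spectrum. For instance, the inequality $(\tr P^k)^m\le n^{m-1}\tr P^{km}$ of Loewy and London [L--L] and Johnson [Joh] amounts to (1.2) for the polynomials $x^{km}-mc^{m-1}x^k+(m-1)c^m$, $c\ge0$.

Equation (1.1) has been solved for $n\le3$ [L--L], for $n=4$ (see [Tor]), and for $n=5$ with trace zero [L--M]. Many sufficient conditions are collected in the survey [J--M--P--P]. Boyle and Handelman [B--H] determined when (1.1) is solvable for some unspecified $n$, and Laffey [Laf] bounded this $n$ in the case of positive trace. In the negative direction, Borobia and Canogar [B--C] proved that the problem is NP-hard, even for real spectra. To our knowledge this is the strongest negative result so far. It leaves room for an answer consisting of a combinatorial search followed by simple numerical tests, and it says nothing about (1.2).

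We show that (1.1) is as general as an arbitrary system of real polynomial inequalities. In Section 3 we solve the equation exactly for a certain family of polynomials. The answer is a quadratic inequality over the cone of polynomials with nonnegative coefficients. In Section 4 we deduce that every compact semialgebraic set is an affine section of the set of realizable polynomials (Theorem 4.3). It follows that (1.1) is complete for the existential theory of the reals, and that its rational version is equivalent to Hilbert's tenth problem over $\mathbb Q$. We also prove, with no hypothesis from complexity theory, that inequalities of exponential degree are unavoidable. In Section 5 we show that the order in the Boyle-Handelman theorem is hard even to approximate. In Section 6 we prove that no algorithm decides (1.2) (Theorem 6.1). Thus the necessary conditions of this form cannot be effectively listed.

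These results concern the general problem. They do not cover its real and symmetric versions (see Remark 4.7), and we do not take up the particular questions on Collatz-Wielandt numbers left open in [T--S 2].

\section{Preliminaries}

The coefficient of $t^k$ in a polynomial or power series $f$ is written $[f]_k$. Inequalities between polynomials are always coefficientwise, and $|x|\le f$ means $-f\le x\le f$. The letter $P$ is reserved for a square nonnegative matrix. We say that $P$ {\it realizes} $\det(I-tP)$, and we write $\NN_n$ for the set of polynomials realized in order $n$. Clearly $\NN_n\subseteq\NN_{n+1}$.

The digraph of $P=(p_{uv})$ has an arc $u\to v$ of weight $p_{uv}$ whenever $p_{uv}>0$. A {\it cycle} is a directed cycle without repeated vertices. Its length is $|C|$, and its weight $w(C)$ is the product of the weights of its arcs. Two cycles {\it meet} if they share a vertex, and are {\it disjoint} otherwise. Expansion of the determinant gives
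\begin{equation}
\det(I-tP)=\sum_{\mathcal C}\ \prod_{C\in\mathcal C}\bigl(-w(C)t^{|C|}\bigr),
\end{equation}
where $\mathcal C$ runs over the sets of pairwise disjoint cycles. In particular, the lowest nonconstant term occurs at the length of a shortest cycle.

\begin{lemma}
We have $\tr P^k\ge\sum|C|\,w(C)w(C')$, summed over the ordered pairs $(C,C')$ of cycles, equal or not, that meet and have total length $k$. Equality holds if no cycle has length $k$ and every cycle has length greater than $k/3$.
\end{lemma}

\pf
The trace is the total weight of the closed walks of length $k$ with a specified starting vertex. Given $(C,C')$ and a vertex $v$ of $C$, follow $C$ from $v$ to the first vertex that lies on $C'$, go once around $C'$, and then finish $C$. The first cycle that this walk closes is $C'$, and erasing it leaves $C$. So distinct triples $(v,C,C')$ give distinct walks. Under the extra hypotheses, erasing the first cycle from any closed walk of length $k$ leaves a closed walk of positive length less than $2k/3$, which must be a cycle. Hence every walk is obtained.
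\epf

Recall that $\exists\R$ is the class of decision problems that reduce in polynomial time to the real solvability of a system of integer polynomial equations and inequalities. It contains NP and is believed to be larger. We write $\chi(G)$ and $\chi^*(G)$ for the chromatic number and the fractional chromatic number of a graph $G$.

Let $\Gamma$ be a finite alphabet, and let $\Theta$ be a set of $2\times2$ blocks over $\Gamma\cup\{\#\}$. A {\it $\Theta$-picture} is a nonempty rectangular array over $\Gamma$ such that, when it is surrounded by a frame of symbols $\#$, all its $2\times2$ blocks belong to $\Theta$.

We shall use the following known results.

\begin{theorem}
{\rm (i) [A--A--M]} It is $\exists\R$-complete to decide whether a system of equations of the forms $u=1$, $u+v=w$, $uv=1$ has a solution with all unknowns in $[1/2,2]$.

{\rm (ii) [Zuc], [Lov]} For each $\varepsilon>0$ it is NP-hard to approximate the chromatic number of a graph $G$ on $N$ vertices within a factor $N^{1-\varepsilon}$. Also, $\chi(G)\le(1+\ln N)\chi^*(G)$.

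{\rm (iii) [G--R]} No algorithm decides, given $\Gamma$ and $\Theta$, whether a $\Theta$-picture exists.
\end{theorem}

\section{The equation {\boldmath $\det(I_n-tP)=p(t)$, $P\ge0$}}

\begin{theorem}
Let $\F$ be a subfield of $\R$, and let $f,g\in\F[t]$ satisfy $f\ge0$, $\deg f\le m$ and $\deg g\le2m$. Let $\alpha\ge4m+5$ be an integer, and put $\beta=\alpha+m+1$, $n=2\alpha+4m+4$ and
\begin{equation}
p=(1-t^\alpha-t^\beta f)^2-t^{2\beta}g-t^{n-1}-t^n .
\end{equation}
Then the following are equivalent.
\begin{enumerate}\itemsep=0pt
\item[{\rm (a)}] $p$ is realized by a nonnegative matrix over $\F$ of order less than $3\alpha$.
\item[{\rm (b)}] There exists $x\in\F[t]$ with $|x|\le f$ and $x^2\le g$.
\item[{\rm (c)}] $p$ is realized by a primitive $n\times n$ lower Hessenberg matrix over $\F$ whose superdiagonal entries are all $1$.
\end{enumerate}
When $\F=\R$, we can add two further conditions, where $\tilde p(z)=z^np(1/z)$.
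\begin{enumerate}\itemsep=0pt
\item[{\rm (d)}] The companion matrix of $\tilde p$ leaves a simplicial cone invariant.
\item[{\rm (e)}] $1/\tilde p(z)=u^T(zI_n-P)^{-1}v$ for some nonnegative $P$, $u$ and $v$.
\end{enumerate}
\end{theorem}

\pf
(b)$\Longrightarrow$(c): Put $h=n/2$ and
\[
a=t^\alpha+t^\beta(f+x),\quad d=t^\alpha+t^\beta(f-x),\quad y=t^{2\beta}(g-x^2)+t^{n-1}+t^n .
\]
These polynomials are nonnegative, and $p=(1-a)(1-d)-y$. The degrees of $a$ and $d$ are less than $h$, and all terms of $y$ have degree greater than $h$. Take the path $1\to2\to\cdots\to n$ with weights $1$. Add arcs $i\to1$ of weight $[a]_i$ and $h+i\to h+1$ of weight $[d]_i$ for $1\le i\le h$, and arcs $k\to1$ of weight $[y]_k$ for $k>h$. Each cycle uses exactly one added arc. The only disjoint pairs consist of one cycle coming from $a$ and one coming from $d$, and all such pairs are disjoint. By (2.1) the matrix realizes $p$. It is primitive, since it has cycles of lengths $n$ and $n-1$.

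(c)$\Longrightarrow$(a): This holds because $n<3\alpha$.

(a)$\Longrightarrow$(b): Expand
\[
p=1-2t^\alpha-2t^\beta f+t^{2\alpha}+2t^{\alpha+\beta}f+t^{2\beta}(f^2-g)-t^{n-1}-t^n .
\]
The summands occupy disjoint ranges of degrees, in increasing order. By (2.1) no cycle is shorter than $\alpha$. Since the order is less than $3\alpha$,
\begin{equation}
\mbox{no three cycles are pairwise disjoint.}
\end{equation}
Call a cycle {\it short} if its length is less than $2\alpha$, and an {\it anchor} if its length is $\alpha$. Both members of a disjoint pair are short. By (2.1) the anchors have total weight $2$, the cycles of length $\beta+i$ have total weight $2[f]_i$ for $0\le i\le m$, and there are no other short cycles. Let $\pi_k$ be the sum of $w(C)w(C')$ over the unordered disjoint pairs of total length $k$. Then (2.1) and (3.2) give
\begin{equation}
\pi_k\ge[p]_k\qquad(k\ge2\alpha).
\end{equation}

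For a cycle $C$, let $\delta(C)$ be the total weight of the anchors disjoint from $C$. If $C$ and $C'$ are disjoint, no anchor is disjoint from both, so
\begin{equation}
\delta(C)+\delta(C')\le2 .
\end{equation}
We claim that $\delta(C)=1$ for every short cycle. Summing over anchors, we have $\sum w(C)\delta(C)=2\pi_{2\alpha}$. Moreover, $\sum w(C)\delta(C)^2$ is the sum of $w(C)w(C')(\delta(C)+\delta(C'))$ over the disjoint pairs of anchors, and so is at most $2\pi_{2\alpha}$. Hence
\[
\sum w(C)(\delta(C)-1)^2\le2-2\pi_{2\alpha}\le0 ,
\]
which proves the claim for anchors. Now (3.4) gives $\delta(C)\le1$ for every cycle, while (3.3) gives
\[
\sum_{|C|=\beta+i}w(C)\delta(C)=\pi_{\alpha+\beta+i}\ge2[f]_i=\sum_{|C|=\beta+i}w(C).
\]
The claim follows.

Fix two disjoint anchors $C_+$ and $C_-$. Let $C$ be a short cycle, and choose an anchor $C'$ disjoint from it. Equality holds in (3.4), so every anchor is disjoint from $C$ or from $C'$. By (3.2), $C_+$ and $C_-$ cannot both be disjoint from $C$, nor both from $C'$. Thus $C$ is disjoint from exactly one of $C_+$ and $C_-$. This divides the short cycles into two families. By (3.2), any two cycles of the same family meet.

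Write the total weights of the cycles of length $\beta+i$ in the two families as $[f+x]_i$ and $[f-x]_i$. This defines $x\in\F[t]$ with $|x|\le f$. A disjoint pair has one member in each family, so for $0\le k\le2m$,
\[
[f^2-g]_k\le\pi_{2\beta+k}\le[(f+x)(f-x)]_k .
\]
Therefore $x^2\le g$.

{\it Last Part.} Each of (d) and (e) yields a nonnegative matrix with characteristic polynomial $\tilde p$, and hence implies (a). Conversely, the matrix $P$ in (c) is nonderogatory, so it is similar to the companion matrix. Also, the $(1,n)$ entry of $(zI_n-P)^{-1}$ is $1/\tilde p(z)$.
\epf

\begin{remark}
{\rm
The closest predecessor of Theorem 3.1 is the work of Torre-Mayo et al.\ [Tor], who used (2.1) to solve (1.1) when $p\equiv1\pmod{t^k}$ and $n\le2k+1$. Realizations by linked companion blocks are a familiar device; compare [L--M] and [K--O--R]. The computation with the anchors is the equality case of Mantel's theorem on triangle-free graphs, in the weighted form of Motzkin and Straus [M--S]. Its role here is to force every realization to behave like the one with two blocks.}
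\end{remark}

\section{The inequality {\boldmath $x^2\le g$, $|x|\le f$}}

We first show that condition (b) of Theorem 3.1 can express linear equations.

\begin{lemma}
Let $B$ and $C\ne0$ be nonnegative polynomials of degree at most $W$. Let $b_i$ $(i\in I)$ and $c_j$ $(j\in J)$ be real numbers, where $I,J\subseteq\{0,\ldots,2W\}$. Then there are polynomials $f,g$ as in Theorem 3.1, with $m=7W+3$, such that for every field $\F\subseteq\R$ containing the data, condition {\rm (b)} holds if and only if some $Z\in\F[t]$ satisfies
\begin{equation}
|Z|\le B,\qquad[CZ]_i=b_i\ \ (i\in I),\qquad[Z^2]_j\le c_j\ \ (j\in J).
\end{equation}
Here $f$ depends only on $B$, $C$ and $W$, and $g$ is an injective affine function of the numbers $b_i$, $c_j$.
\end{lemma}

\pf
Put $T=t^{2W+1}$ and $f=C+TC+T^3B$. Then $|x|\le f$ means that $x=U+TV+T^3Z$ with $|U|,|V|\le C$ and $|Z|\le B$. In
\[
x^2=U^2+2T\,UV+T^2V^2+2T^3UZ+2T^4VZ+T^6Z^2
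\]
the six summands occupy disjoint ranges of degrees. Obtain $g$ from $f^2$ by replacing the summand $2TC^2$ by $-2TC^2$, the coefficients of $T^3t^i$ and $T^4t^i$ by $2b_i$ and $-2b_i$ for $i\in I$, and the coefficient of $T^6t^j$ by $c_j$ for $j\in J$.

Since $|x|\le f$ implies $x^2\le f^2$, only the altered coefficients impose conditions. If $UV\le-C^2$, then $U(1)V(1)\le-C(1)^2$. Together with $|U|,|V|\le C$ this forces $U=-V=\pm C$. Replacing $x$ by $-x$, we may take $U=C$ and $V=-C$. For this choice the remaining conditions are exactly (4.1).
\epf

By a {\it bounded system} we mean finitely many linear equations and equations of the form $uv=w$, in unknowns restricted to an interval $[-K,K]$ with $K\ge1$. By naming intermediate results, any polynomial equation in bounded unknowns can be written in this form.

\begin{theorem}
For every bounded system there are $f,g$ as in Theorem 3.1 such that, over each field $\F\subseteq\R$ containing the data, the system is solvable if and only if condition {\rm (b)} holds. The polynomial $g$ is an injective affine function of the constant terms of the linear equations, and $f$ and $m$ do not depend on them. For integer data, $f$ and $g$ have integer coefficients and are computable in polynomial time, and $m$ is polynomially bounded.
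\end{theorem}

\pf
For each unknown $u$ form the quadruple $(u,-u,0,0)$. For each equation $uv=w$ form the two quadruples $(u,w,-1,v)$ and $(-u,w,1,v)$. List all of these as $(z_{i0},z_{i1},z_{i2},z_{i3})$, $0\le i<N$. The product equations are then equivalent to
\begin{equation}
z_{i0}z_{i3}+z_{i1}z_{i2}\le0\qquad(0\le i<N).
\end{equation}
Now regard the $z_{ij}$ as independent unknowns in $[-K,K]$. The requirement that the quadruples have the stated forms is linear. Since both $u$ and $-u$ occur among the unknowns, this requirement and the original linear equations can be written as $R$ equations
\begin{equation}
\sum_{i,j}L_{r,ij}z_{ij}=b_r\qquad(1\le r\le R)
\end{equation}
with all $L_{r,ij}\ge0$.

Let $e_i$ be the number obtained by reading the binary digits of $i$ in base $3$. Then $e_i\le N^2$, and $e_i+e_{i'}=2e_k$ only if $i=i'=k$. Put $v_{ij}=7e_i+j$ and $D=1+\max v_{ij}$, and let
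\[
Z=\sum z_{ij}t^{v_{ij}},\qquad B=K\sum t^{v_{ij}},\qquad C=\sum L_{r,ij}\,t^{rD-v_{ij}} .
\]
Then $[CZ]_{rD}$ is the left side of (4.3), and $[Z^2]_{14e_i+3}$ is twice the left side of (4.2). Apply Lemma 4.1 with $W=RD$.
\epf

We can now prove the universality theorem.

\begin{theorem}
Let $S\subseteq\R^d$ be a compact semialgebraic set, and let $0<\varepsilon<1/2$. Then there are an integer $n$ and an injective affine map $y\mapsto p_y$ from $\R^d$ to the polynomials of degree $n$ with constant term $1$, for which the following are equivalent.
\begin{enumerate}\itemsep=0pt
\item[{\rm (a)}] $y\in S$.
\item[{\rm (b)}] $p_y\in\NN_n$.
\item[{\rm (c)}] $p_y$ is realized by a primitive matrix of order $n$.
\item[{\rm (d)}] $p_y\in\NN_{n'}$ for some $n'\le(3/2-\varepsilon)n$.
\end{enumerate}
Furthermore, $[p_y]_k=0$ for $1\le k\le(1/2-\varepsilon)n$.
\end{theorem}

\pf
A closed semialgebraic set is a finite union of sets of the form $\{y:q_{i1}(y)\ge0,\ldots,q_{ir}(y)\ge0\}$, with polynomials $q_{ij}$ [B--C--R, Theorem 2.7.2]. Hence $S$ is the projection of the zero set of
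\[
Q(u,w)=\prod_i\sum_j\bigl(q_{ij}(u)-w_j^2\bigr)^2,
\]
and this zero set is compact. So the equations $Q(u,w)=0$ and $u=y$ can be written as a bounded system in which $y$ appears only in the constant terms. Apply Theorem 4.2, and then Theorem 3.1 with $\alpha$ large. As $\alpha\to\infty$ we have $\alpha/n\to1/2$.
\epf

The constant $1/2$ in the last assertion is best possible. If $[p]_k=0$ for $1\le k\le n/2$, a realization of order $n$ has no disjoint cycles. Then (1.1) is solvable if and only if the companion matrix is nonnegative.

\begin{coro}
Each of the following problems is $\exists\R$-complete.
\begin{enumerate}\itemsep=0pt
\item[{\rm (i)}] Decide whether a given integer polynomial is the characteristic polynomial of a nonnegative matrix $($or of a primitive matrix$)$.
\item[{\rm (ii)}] Decide whether a given integer matrix leaves a simplicial cone invariant.
\item[{\rm (iii)}] Decide whether a given rational function in $\mathbb Q(z)$, of degree $n$, has the form $u^T(zI_n-P)^{-1}v$ with $P,u,v$ nonnegative.
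\end{enumerate}
\end{coro}

\pf
The systems of Theorem 2.2(i) become bounded systems with $K=2$ if we express $1/2\le u\le2$ by a new unknown $u'$ with $3u'=8u-10$. Hardness follows from Theorems 4.2 and 3.1 with $\alpha=4m+5$. For membership, note that characteristic polynomials and matrix powers have arithmetic circuits of polynomial size. Primitivity means that $P^{(n-1)^2+1}$ is positive. Problem (ii) asks for $X$, $Y$ and $P\ge0$ with $AX=XP$ and $XY=I_n$. In (iii) it suffices to compare the expansions at infinity up to the term in $z^{-2n}$.
\epf

Problem (iii) is the basic case of the minimal positive realization problem of systems theory; see [B--F].

\begin{coro}
{\rm (i)} For each real algebraic number $\theta$ there is an integer polynomial which is the characteristic polynomial of a nonnegative matrix over a subfield $\F$ of $\R$ if and only if $\theta\in\F$.

{\rm (ii)} The solvability of $(1.1)$ in rational matrices is decidable if and only if the solvability of polynomial equations in rational numbers is decidable.
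\end{coro}

\pf
(i) The minimal polynomial of $\theta$ and a rational isolating interval give a bounded system with integer data. Apply Theorems 4.2 and 3.1.

(ii) ``If'' part: Write each entry of $P$ as a sum of four squares.

``Only if'' part: Let $Q(w_1,\ldots,w_k)$ be an integer polynomial, with homogenization $\tilde Q$. Then $Q$ has a rational zero if and only if
\[
\tilde Q(r_1,\ldots,r_k,u)=0,\qquad uv=a^2-2
\]
has a rational solution. Indeed, the second equation forces $u\ne0$. If a solution exists, there is one with all unknowns in $[-2,2]$: scale $(r,u)$ down, and take $a$ close to $\sqrt2$. So Theorems 4.2 and 3.1 apply with $\F=\mathbb Q$.
\epf

By the Tarski-Seidenberg theorem, $\NN_n$ is defined by a Boolean combination of polynomial inequalities in the coefficients. The next result shows how large these must be.

\begin{coro}
There is a constant $c>0$ such that, for all large $n$, every such definition of $\NN_n$ contains a polynomial of degree at least $2^{cn}$.
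\end{coro}

\pf
Fix $k\ge1$. In Lemma 4.1 take $s=t^{2k+1}$, $C=1+s$ and $B=2^k(1+s+s^3)(1+t+\cdots+t^k)$. Then $Z=X+sX'+s^3Y$ with $X,X',Y$ of degree at most $k$. The polynomials $X$, $X+X'$ and $Y$ occur as separate blocks of $CZ$, and $2XY$ and $2X'Y$ occur as separate blocks of $Z^2$. So, for a monic $H$ of degree $2k$ and a real $y$, the conditions (4.1) can express
\[
X'=-X,\quad[X]_k=[Y]_k=1,\quad[X]_{k-1}=y,\quad XY=H .
\]
Let $S$ be the set of pairs $(H,y)\in\R^{2k+1}$ for which these are solvable with $|Z|\le B$. Here $m=O(k)$, and the intervals $[2\alpha+4m+4,3\alpha)$ cover all integers $n\ge12m+16$. By Theorem 3.1, $S$ is an affine section of $\NN_n$ for every such $n$.

Restrict a definition of $\NN_n$ to this section, and discard the polynomials that become zero. Each $H$ allows only finitely many $y$, so $S$ has empty interior. Hence at each point of $S$ one of the remaining polynomials vanishes. But $S$ contains the points
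\[
\Bigl(\prod_{i=1}^{2k}(t+r_i),\ r_1+\cdots+r_k\Bigr),\qquad r\in[0,1]^{2k}.
\]
So one of these polynomials, say $G(H,y)$, vanishes identically in $r$ under this substitution. By symmetry, $G(H,\cdot)$ vanishes at every sum of $k$ of the $r_i$. For generic $r$ it is nonzero and these sums are distinct. Thus $\deg G\ge\binom{2k}{k}\ge2^k$, and $k$ can be taken proportional to $n$.
\epf

\begin{remark}
{\rm
Universality theorems of this kind go back to Mn\"ev [Mne]. Shitov [Shi] proved one for nonnegative factorizations, where all entries of a matrix are available to carry the encoding. Here only the eigenvalues are prescribed. Our realizations have $\tr P^2=0$, so their spectra are not real. We {\it do not know} whether universality holds for real spectra or for symmetric matrices. Nor do we know whether $\exists\R$-hardness persists for lists of eigenvalues with rational real and imaginary parts.}
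\end{remark}

\section{The least order of a realization}

Knowing the least order of a primitive matrix with a prescribed nonzero spectrum is tantamount to solving (1.1) (see [B--H] and [B--S]). One may still hope for an estimate that is correct up to a moderate factor. The next result shows that such an estimate would also estimate chromatic numbers.

\begin{theorem}
Given a graph $G$ on $N\ge2$ vertices, put $\gamma=16N^2+1$. One can compute in polynomial time an integer polynomial $p$ of degree less than $5\gamma$ such that

{\rm (i)} every nonnegative realization of $p$ has order at least $\gamma\chi^*(G)$;

{\rm (ii)} $p$ has a primitive realization of order at most $8\gamma\chi(G)$.
\end{theorem}

\pf
Put $h=\gamma+8N^2$ and $M=3\gamma+h$, so that $2h<3\gamma$ and $M<5\gamma$. By the construction of Erd\H os and Tur\'an [E--T], choose distinct integers $\ell_v\in[\gamma,h]$, one for each vertex of $G$, such that $\ell_u+\ell_v$ determines $\{u,v\}$. Let
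\[
p=1-\sum_vt^{\ell_v}+\sum_{uv\in E(G)}t^{\ell_u+\ell_v}-(N+1)^6\sum_{i=3\gamma}^Mt^i .
\]

(i) Consider a realization of order $n$. By (2.1), the cycles of length $\ell_v$ have total weight $1$, and there are no other cycles of length less than $2\gamma$. For an edge $uv$, the coefficient of $t^{\ell_u+\ell_v}$ can equal $1$ only if every cycle of length $\ell_u$ is disjoint from every cycle of length $\ell_v$. Choose a cycle $C_v$ of length $\ell_v$ for each $v$. For each vertex $x$ of the digraph, the set $\{v:x\in C_v\}$ is independent in $G$. These $n$ sets cover every $v$ at least $\gamma$ times, so $\chi^*(G)\le n/\gamma$.

(ii) Take a proper coloring with $k=\chi(G)$ colors. Let $a_j$ be the sum of $t^{\ell_v}$ over the vertices of color $j$. Put $\Pi_j=(1-a_1)\cdots(1-a_j)$, and let $p_j$ be the power series $p/\Pi_j$ truncated after degree $M$. Thus $p_0=p$.

We have $0\le1/\Pi_j\le1/(1-\sum t^{\ell_v})$, so the coefficients of $1/\Pi_j$ up to degree $M$ have sum at most $(N+1)^4$. It follows that $[p_j]_i<0$ for $3\gamma\le i\le M$. Now
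\[
y_j=(1-a_j)p_j-p_{j-1}
\]
has no terms of degree at most $M$. Its higher terms are those of $-a_jp_j$, and they involve only coefficients of $p_j$ beyond degree $3\gamma$. Hence $y_j$ is nonzero and nonnegative. Below degree $3\gamma$, the polynomial $\Pi_k-p$ is the sum of $t^{\ell_u+\ell_v}$ over the nonadjacent pairs with different colors, and $p_k$ agrees with $1-(\Pi_k-p)$. Therefore $p_k=1-z$ with $z\ge0$, and
\begin{equation}
p=\Pi_k(1-z)-\sum_{j=1}^k\Pi_{j-1}y_j .
\end{equation}

For each $j$ take a path with $h$ vertices and first vertex $b_j$, with an arc of weight $[a_j]_i$ from its $i$th vertex back to $b_j$. Take a further path $o_1\to\cdots\to o_{M+h}$, with arcs $o_i\to o_1$ of weight $[z]_i$. Add the path $b_1\to\cdots\to b_k\to o_1$, and arcs $o_i\to b_j$ of weight $[y_j]_{i+k-j+1}$. All arcs on the paths have weight $1$. A cycle that uses $o_i\to b_j$ passes through $o_1,b_j,\ldots,b_k$, and is disjoint precisely from the cycles that come from $a_1,\ldots,a_{j-1}$. So (2.1) gives (5.1). The order is $kh+M+h\le8\gamma k$. After the vertices on no cycle are deleted, the matrix is irreducible because $y_1\ne0$, and primitive because $[z]_{M-1}$ and $[z]_M$ are positive.
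\epf

Since $\deg p=O(N^2)$, Theorem 2.2(ii) yields the following.

\begin{coro}
For each $\varepsilon\in(0,1/2)$, it is NP-hard to approximate the least $n$ with $p\in\NN_n$ within a factor $(\deg p)^{1/2-\varepsilon}$, even among the integer polynomials $p$ that have primitive realizations.
\end{coro}

\section{The inequality {\boldmath $\tr q(P)\ge0$}}

The closure of the set of normalized moment vectors $\frac1n(\tr P,\ldots,\tr P^k)$, over all orders $n$, is convex, as one sees by taking direct sums. So it is described completely by the inequalities (1.2). If $q(0)=0$, then (1.2) holds only when $q\ge0$; test it on a single cycle of small weight. A constant term changes the situation entirely.

\begin{theorem}
No algorithm decides, for a given $q\in\Z[x]$, whether $\tr q(P)\ge0$ for all square nonnegative matrices $P$.
\end{theorem}

Given $\Gamma$ and $\Theta$, we shall compute a polynomial $q$ that violates (1.2) if and only if a $\Theta$-picture exists. We first set up the encoding and prove two lemmas.

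Adjoin to $\Gamma$ three symbols $\mathsf h,\mathsf v,\mathsf c$. We call $\mathsf h$ and $\mathsf c$ {\it horizontal}, and $\mathsf v$ and $\mathsf c$ {\it vertical}. A $2\times2$ block over the enlarged alphabet is {\it admissible} if it contains a letter of $\Gamma$, it belongs to $\Theta$ once the new symbols are replaced by $\#$, each of its rows has zero or two horizontal symbols, and each of its columns has zero or two vertical symbols.

A {\it mark} is a position in $(\Z/4\Z)^2$ together with a symbol. Number the marks $\sigma=1,\ldots,r$, and put
\[
a=10^{2r+3},\qquad\lambda_\sigma=a+10^\sigma,\qquad\xi_\sigma=4a+10^{r+\sigma}.
\]
A sum of at most nine of the numbers $\lambda_\sigma,\xi_\sigma$ determines its summands. We introduce three sorts of {\it types}, each type having a length.
\begin{itemize}\itemsep=0pt
\item For each mark $\sigma$, the type $X_\sigma$ has length $\xi_\sigma$.
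\item For each mark $\sigma$, the type $Y_\sigma$ has length $\xi_\sigma+\lambda_\sigma$.
\item A {\it tile} type is an admissible block placed on a square $z+\{0,1\}^2$, where $z\in(\Z/4\Z)^2$. It consists of four marks, and its length is the sum of their $\lambda_\sigma$. We call $z$ its {\it position} and $z\bmod2$ its {\it parity}. It is a {\it corner} if its lower left symbol is $\mathsf c$.
\end{itemize}
The lengths are distinct and lie strictly between $4a$ and $6a$. We identify each type with its length, and write $L$ for the set of types.

The following pairs of distinct types, and no others, are {\it compatible}: $X_\sigma$ and $Y_\sigma$; $Y_\sigma$ and a tile containing $\sigma$; and two tiles at different positions whose squares overlap and whose symbols agree on the overlap. Then
\begin{equation}
\mbox{if $i,j\in L$ are equal or compatible, no other pair in $L$ has sum $i+j$.}
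\end{equation}
Indeed, the sum determines the summands $\xi_\sigma$ and $\lambda_\sigma$. These clearly determine the pair unless both types are tiles. Two overlapping squares are determined by their points counted with multiplicity, and each of these points carries only one symbol.

We form five {\it classes} of types. One consists of all the $Y_\sigma$. Each of the other four consists of all the $X_\sigma$ and all tiles of one parity. No two types in a class are compatible.

A {\it packing} is a family of subsets of $\{1,\ldots,n\}$ whose cardinalities belong to $L$, such that any two members that meet have compatible types. According to its type, a member is called an $X$, a $Y$ or a tile. For a packing, let $u_0$ be the number of pairs consisting of a vertex and a class such that no member of that class contains the vertex. Let $N_*$ be the number of corners. Consider the following counts:
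\begin{enumerate}\itemsep=0pt
\item[(1)] for each $X$, the number of $Y$'s that it meets;
\item[(2)] for each $Y$ and each parity, the number of tiles of that parity that it meets;
\item[(3)] for each tile, at position $z$ say, and each of the four {\it adjacent} positions $z\pm(1,0)$, $z\pm(0,1)$, the number of tiles there that it meets.
\end{enumerate}
For $s=1,2,3$, let $E_s$ be the sum of $k-1$, and $u_s$ the sum of $|k-1|$, over all counts $k$ in item $(s)$. Put $u=u_0+u_1+u_2+u_3$. An $X$ is {\it regular} if it meets exactly one $Y$. A $Y$ is {\it regular} if it meets exactly one $X$ and four tiles. A tile is {\it regular} if it meets exactly four $Y$'s and four adjacent tiles.

The constants implied by $O(\cdot)$ below are computable from $a$, and do not depend on $n$ or on the packing.

\begin{lemma}
For every packing the following hold.

{\rm (i)} $E_s\ge u_s-O(u_0+\cdots+u_{s-1})$ for $s=1,2,3$.

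{\rm (ii)} All but $O(u)$ members are regular.

{\rm (iii)} If no $\Theta$-picture exists, then $N_*=O(u)$.
\end{lemma}

\pf
A vertex lies in at most five members, so a member meets at most $30a$ others. Whenever we discard some exceptional members, we may therefore also discard those that meet them, at the cost of a constant factor. Note that $u_s-E_s$ is twice the number of zero counts in item $(s)$.

With $O(u_0)$ exceptions, a member has all its vertices covered by all five classes. Such an $X$ meets a $Y$, which proves (i) for $s=1$.

With $O(u_0+u_1)$ exceptions, each $X$ is contained in a $Y$, and each $Y$ contains every $X$ that it meets. Such a $Y$ is too small to contain two $X$'s, so it has a vertex in no $X$. This vertex lies in a tile of each parity. This proves (i) for $s=2$.

With $O(u_0+u_1+u_2)$ exceptions, each $Y$ also meets exactly one tile of each parity. Being larger than any tile, it then contains exactly one $X$. If its type is $Y_\sigma$, its other $\lambda_\sigma$ vertices, which we call its {\it core}, lie in all four tiles. Tiles meet no $X$. So, with $O(u_0+u_1+u_2)$ exceptions, each tile is a disjoint union of cores. Its length shows that there are exactly four of them, one for each of its marks. A vertex in the core for $\sigma$ lies in four tiles, whose squares are the four squares containing the position of $\sigma$. Hence the tile meets a tile at each adjacent position. This proves (i) for $s=3$. Discarding the tiles that contribute to $u_3$, we obtain (ii).

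For (iii), let $F$ be a tile at position $z$. Write $RF=F'$ if $F'$ is the only tile at $z+(1,0)$ that meets $F$, and $F$ is the only tile at $z$ that meets $F'$. Define $UF$ in the same way, using $(0,1)$. Thus $R$ and $U$ are partial injections of a finite set. Call $F$ {\it good} if $RUF$ and $URF$ are defined and equal. All but $O(u)$ tiles are good. Indeed, away from the exceptions, a vertex in the upper right core of $F$ lies in $RF$, in $UF$, and in a fourth tile, which must be both $URF$ and $RUF$.

Call a tile horizontal if its lower left symbol is horizontal. By admissibility, $RF$ is horizontal if and only if $F$ is. Let $F$ be a corner. Let $k\ge1$ be least such that $R^kF$ is undefined or is a corner. For $0\le i<k$, let $l_i\ge1$ be least such that $U^{l_i}R^iF$ is undefined or is horizontal. These numbers exist by injectivity. Put
\[
\Delta(F)=\{U^jR^iF:\ 0\le i<k,\ 0\le j<l_i\}.
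\]
We recover $F$ from any member of $\Delta(F)$ by applying $U^{-1}$ until we reach a horizontal tile, and then $R^{-1}$ until we reach a corner. So the sets $\Delta(F)$ are pairwise disjoint.

Suppose that all tiles in $\Delta(F)$ are good. By induction on $j$, we have $RU^jR^iF=U^jR^{i+1}F$ for $i<k$ and $j\le l_i$. Hence the $l_i$ have a common value $l$, and the blocks fit together into a $(k+1)\times(l+1)$ array. By admissibility and the choice of $k$ and $l$, the horizontal symbols fill exactly its first and last rows, and the vertical symbols fill exactly its first and last columns. Its interior is nonempty, since every block contains a letter of $\Gamma$. So the interior is a $\Theta$-picture. If there is no $\Theta$-picture, each $\Delta(F)$ therefore contains a tile that is not good, and (iii) follows.
\epf

Choose an integer $\kappa$ that serves as the constant in (i) and (iii), and put $c_s=(\kappa+1)^{4-s}$. If no $\Theta$-picture exists, every packing satisfies
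\begin{equation}
\mathcal E:=c_1E_1+c_2E_2+c_3E_3-N_*\ \ge\ u-O(u_0).
\end{equation}

For compatible types $i,j$, let $c_{ij}$ be $c_1$ for an $X$ and a $Y$, $c_2$ for a $Y$ and a tile, $2c_3$ for two adjacent tiles, and $0$ for two tiles that are not adjacent. Define $b_i,\gamma_i,\mu_i$ by the table
\[
\begin{array}{c|ccc}
i&b_i&\gamma_i&\mu_i\\\hline
X_\sigma&c_1&c_1&4\\
Y_\sigma&c_1+4c_2&4c_2&1\\
\mbox{tile, not a corner}&4c_2+8c_3&4c_3&1\\
\mbox{corner}&4c_2+8c_3&4c_3+1&1
\end{array}
\]
We also use members, or cycles, as subscripts in place of their types. Then $\mathcal E=\sum c_{CC'}-\sum\gamma_C$, where the first sum is over the unordered pairs of distinct members that meet. Since $\mu_i$ is the number of classes containing $i$, we have $u_0=5n-\sum\mu_C|C|$. If $\beta_C$ denotes the sum of $c_{CC'}$ over the other members $C'$ that meet $C$, then $\beta_C=b_C$ for every regular $C$.

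For a large integer $K$ put $D_i=K\mu_i\,i+\gamma_i-b_i>0$. For types $i,j$ that are not compatible, including the case $i=j$, put $c_{ij}=D_i+D_j$. Given a digraph on $n$ vertices, assign an arbitrary number $w_C\ge0$ to each cycle whose length is in $L$, and let
\[
\Phi(w)=5Kn+\sum_CD_C(w_C^2-2w_C)+\sum_{\{C,C'\}}c_{CC'}w_Cw_{C'}-\sum_Cb_Cw_C ,
\]
where $\{C,C'\}$ runs over the unordered pairs of distinct such cycles that meet.

\begin{lemma}
One can compute $K$ so that, if no $\Theta$-picture exists, then $\Phi(w)\ge0$ for every digraph and every $w\ge0$.
\end{lemma}

\pf
Suppose that two distinct cycles $C,C'$ with $w_C,w_{C'}>0$ meet, and that their types are not compatible. If we add $\theta$ to $w_C$ and subtract it from $w_{C'}$, the coefficient of $\theta^2$ in $\Phi$ is $D_C+D_{C'}-c_{CC'}=0$. So we can make one of the two numbers zero without increasing $\Phi$. Repeating this, we may assume that the support of $w$ is a packing.

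Write $w_C=1+\epsilon_C$ on this packing. Expansion gives
\begin{equation}
\Phi(w)=Ku_0+\mathcal E+\sum_C(\beta_C-b_C)\epsilon_C+\sum_CD_C\epsilon_C^2+\sum_{\{C,C'\}}c_{CC'}\epsilon_C\epsilon_{C'} .
\end{equation}
The coefficients $c_{CC'}$ that occur here do not depend on $K$, and each member meets at most $30a$ others. So for large $K$ the last two sums together are at least $\frac K2\sum\epsilon_C^2$. By Lemma 6.2(ii), $\sum(\beta_C-b_C)^2=O(u)$. Completing the squares and using (6.2), we get
\[
\Phi(w)\ge(K-O(1))\,u_0+\bigl(1-O(1/K)\bigr)u ,
\]
which is nonnegative once $K$ exceeds a computable bound.
\epf

\noindent
{\it Proof of Theorem 6.1.}
With $J$ running over the five classes, define
\begin{align*}
q_0(x)&=5K+\sum_{i\in L}\frac{D_i}{i}x^{2i}+\sum_{\substack{i,j\in L\\ i<j}}\frac{c_{ij}}{i+j}x^{i+j}-\sum_{i\in L}\frac{2D_i+b_i}{i}x^i,\\
q_1(x)&=\sum_{\substack{1\le k<8a\\ k\notin L}}x^k+\sum_J\Bigl(\sum_{i\in J}x^i-1\Bigr)^2 .
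\end{align*}
Let $q=q_0+Mq_1$, where $M=\sum_{i\in L}i(2D_i+b_i)$. This polynomial is computable from $\Gamma$ and $\Theta$, and a positive multiple of it has integer coefficients. By Theorem 2.2(iii), it suffices to show that $q$ satisfies (1.2) if and only if no $\Theta$-picture exists.

``If'' part: Let $P\ge0$. For $i\in L$ write
\[
\tr P^i=i\sum_{|C|=i}w(C)+\nu_i ,
\]
where $\nu_i$ is the weight of the closed walks of length $i$ that are not cycles. By Lemmas 2.1 and 6.3, with $w_C=w(C)$,
\begin{equation}
\tr q_0(P)\ge\Phi(w)-\sum_{i\in L}\frac{2D_i+b_i}{i}\nu_i\ge-\sum_{i\in L}\frac{2D_i+b_i}{i}\nu_i .
\end{equation}
It remains to bound $\nu_i$. Fix a vertex $v$, write $d_k=(P^k)_{vv}$, and put
\[
\psi_v=\sum_{\substack{1\le k<8a\\ k\notin L}}d_k+\sum_J\Bigl(\sum_{j\in J}d_j-1\Bigr)^2 .
\]
For a nonnegative matrix $B$ we have $\tr(B-I)^2\ge\sum_v(B_{vv}-1)^2$. Hence $\tr q_1(P)\ge\sum_v\psi_v$.

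We claim that $d_kd_{i-k}\le2\psi_v$ whenever $i\in L$ and $1\le k\le i/2$. Note that $d_kd_{i-k}\le d_i$ and $k\notin L$. Let $d=\max_{j\in L}d_j$. If $d\ge2$, then $d_i\le d\le2(d-1)^2\le2\psi_v$. If $d<2$ and $i-k\in L$, then $d_kd_{i-k}\le2d_k\le2\psi_v$. If $d<2$ and $i-k\notin L$, then the product is at most $\min\{2,\psi_v^2\}\le2\psi_v$. This proves the claim.

A closed walk counted by $\nu_i$ is one of at most $i$ cyclic shifts of a concatenation of two closed walks at a common vertex, with lengths $k\le i/2$ and $i-k$. The claim therefore gives $\nu_i\le i^2\sum_v\psi_v\le i^2\tr q_1(P)$. By (6.4) and the choice of $M$, we have $\tr q(P)\ge0$.

``Only if'' part: Suppose that a $\Theta$-picture exists. Repeat it periodically, separating the copies by single rows of $\mathsf h$ and single columns of $\mathsf v$, with $\mathsf c$ at the crossings. All $2\times2$ blocks are then admissible. Pass to a square torus whose side is at least $12$ and is divisible by $4$ and by both periods. Each point of the torus now has a mark.

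Orient the unit squares alternately clockwise and counterclockwise, as on a chessboard. This orients each edge consistently, and every directed path turns at every point. A directed cycle of length less than $12$ lifts to a closed polygon in the plane. Its horizontal and vertical steps alternate, and each kind is even in number, so its length is $4$ or $8$. A simple lattice polygon of length $8$ bounds a tromino or a $2\times2$ square, and so goes straight at some point. Hence the only cycles of length less than $12$ are the unit squares.

Replace each point, with mark $\sigma$ say, by a directed path with $\lambda_\sigma$ vertices. Incoming edges enter its first vertex $y'$, and outgoing edges leave its last vertex $y''$. Take also a new directed path with $\xi_\sigma$ vertices, from $x'$ to $x''$, and add the arcs $y''\to x'$, $x''\to y'$ and $x''\to x'$. Let $P$ be the $(0,1)$ matrix of the resulting digraph.

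Its cycles of length less than $12a$ are one of type $X_\sigma$ and one of type $Y_\sigma$ at each point, and one tile for each unit square. They form a packing with $u=0$ and $N_*>0$. In particular, $\tr P^k=0$ for $1\le k<8a$, $k\notin L$, and $\nu_i=0$ for $i\in L$. For $i,j\in L$ we have $8a<i+j<12a$, so equality holds in Lemma 2.1 with $k=i+j$. By (6.1), only pairs of types $i$ and $j$ contribute. Thus $\tr P^{2i}=\tr P^i$, and for $i\ne j$ the trace of $P^{i+j}$ is $i+j$ times the number of pairs of these types that meet.

Each class partitions the vertices, so it follows that $\tr q_1(P)=0$. It also follows that $\tr q_0(P)$ is the value of $\Phi$ when all $w_C=1$. By (6.3) this value is $-N_*$. Therefore $\tr q(P)<0$.
\epf

\begin{coro}
The set of integer polynomials that satisfy $(1.2)$ is not recursively enumerable. In particular, no sound and effectively axiomatized theory proves all the true inequalities of this form.
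\end{coro}

\pf
The complementary set is recursively enumerable, since a violated inequality is violated by a rational matrix. If both sets were recursively enumerable, (1.2) would be decidable.
\epf

\begin{remark}
{\rm
The shifting of weight in Lemma 6.3 is the symmetrization argument of Motzkin and Straus [M--S]. The nearest relative of Theorem 6.1 that we know of is the theorem of Hatami and Norine [H--N] that linear inequalities between graph homomorphism densities are undecidable. In that setting one may count copies of arbitrary graphs, whereas (1.2) sees only the eigenvalues of one matrix. We {\it do not know} whether (1.2) becomes decidable when $P$ is required to be symmetric.}
\end{remark}

\newpage
\noindent{\bf References}
\begin{description}\itemsep=0pt
\item[{\rm [A--A--M]}] M. Abrahamsen, A. Adamaszek and T. Miltzow, The art gallery problem is $\exists\R$-complete, {\it J. ACM} {\bf 69} (2022), Article 4.
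\item[{\rm [B--F]}] L. Benvenuti and L. Farina, A tutorial on the positive realization problem, {\it IEEE Trans. Automat. Control} {\bf 49} (2004), 651--664.
\item[{\rm [B--C--R]}] J. Bochnak, M. Coste and M.-F. Roy, {\it Real Algebraic Geometry}, Springer, Berlin, 1998.
\item[{\rm [B--C]}] A. Borobia and R. Canogar, The real nonnegative inverse eigenvalue problem is NP-hard, {\it Linear Algebra Appl.} {\bf 522} (2017), 127--139.
\item[{\rm [B--H]}] M. Boyle and D. Handelman, The spectra of nonnegative matrices via symbolic dynamics, {\it Ann. of Math.} {\bf 133} (1991), 249--316.
\item[{\rm [B--S]}] M. Boyle and S. Schmieding, Strong shift equivalence and the generalized spectral conjecture for nonnegative matrices, {\it Linear Algebra Appl.} {\bf 498} (2016), 231--243; arXiv:1501.04697.
\item[{\rm [Els]}] L. Elsner, Monotonie und Randspektrum bei vollstetigen Operatoren, {\it Arch. Rational Mech. Anal.} {\bf 36} (1970), 356--365.
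\item[{\rm [E--T]}] P. Erd\H os and P. Tur\'an, On a problem of Sidon in additive number theory, and on some related problems, {\it J. London Math. Soc.} {\bf 16} (1941), 212--215.
\item[{\rm [G--R]}] D. Giammarresi and A. Restivo, Two-dimensional languages, {\it Handbook of Formal Languages}, Vol. 3, 215--267, Springer, Berlin, 1997.
\item[{\rm [H--N]}] H. Hatami and S. Norine, Undecidability of linear inequalities in graph homomorphism densities, {\it J. Amer. Math. Soc.} {\bf 24} (2011), 547--565.
\item[{\rm [Joh]}] C.R. Johnson, Row stochastic matrices similar to doubly stochastic matrices, {\it Linear and Multilinear Algebra} {\bf 10} (1981), 113--130.
\item[{\rm [J--M--P--P]}] C.R. Johnson, C. Mariju\'an, P. Paparella and M. Pisonero, The NIEP, {\it Oper. Theory Adv. Appl.} {\bf 267} (2018), 199--220.
\item[{\rm [K--O--R]}] K.H. Kim, N.S. Ormes and F.W. Roush, The spectra of nonnegative integer matrices via formal power series, {\it J. Amer. Math. Soc.} {\bf 13} (2000), 773--806.
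\item[{\rm [Laf]}] T.J. Laffey, A constructive version of the Boyle-Handelman theorem on the spectra of nonnegative matrices, {\it Linear Algebra Appl.} {\bf 436} (2012), 1701--1709.
\item[{\rm [L--M]}] T.J. Laffey and E. Meehan, A characterization of trace zero nonnegative $5\times5$ matrices, {\it Linear Algebra Appl.} {\bf 302/303} (1999), 295--302.
\item[{\rm [L--L]}] R. Loewy and D. London, A note on an inverse problem for nonnegative matrices, {\it Linear and Multilinear Algebra} {\bf 6} (1978), 83--90.
\item[{\rm [Lov]}] L. Lov\'asz, On the ratio of optimal integral and fractional covers, {\it Discrete Math.} {\bf 13} (1975), 383--390.
\item[{\rm [Mne]}] N.E. Mn\"ev, The universality theorems on the classification problem of configuration varieties and convex polytopes varieties, {\it Lecture Notes in Math.} {\bf 1346} (1988), 527--543.
\item[{\rm [M--S]}] T.S. Motzkin and E.G. Straus, Maxima for graphs and a new proof of a theorem of Tur\'an, {\it Canad. J. Math.} {\bf 17} (1965), 533--540.
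\item[{\rm [Shi]}] Y. Shitov, A universality theorem for nonnegative matrix factorizations, arXiv:1606.09068.
\item[{\rm [S--W]}] R.J. Stern and H. Wolkowicz, Invariant ellipsoidal cones, {\it Linear Algebra Appl.} {\bf 150} (1991), 81--106.
\item[{\rm [Sul]}] H.R. Suleimanova, Stochastic matrices with real characteristic numbers, {\it Dokl. Akad. Nauk SSSR} {\bf 66} (1949), 343--345.
\item[{\rm [T--S 1]}] B.S. Tam and H. Schneider, On the core of a cone-preserving map, {\it Trans. Amer. Math. Soc.} {\bf 343} (1994), 479--524.
\item[{\rm [T--S 2]}] B.S. Tam and H. Schneider, Linear equations over cones and Collatz-Wielandt numbers, {\it Linear Algebra Appl.} {\bf 363} (2003), 295--332.
\item[{\rm [Tor]}] J. Torre-Mayo, M.R. Abril-Raymundo, E. Alarcia-Est\'evez, C. Mariju\'an and M. Pisonero, The nonnegative inverse eigenvalue problem from the coefficients of the characteristic polynomial. EBL digraphs, {\it Linear Algebra Appl.} {\bf 426} (2007), 729--773.
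\item[{\rm [Van]}] J.S. Vandergraft, Spectral properties of matrices which have invariant cones, {\it SIAM J. Appl. Math.} {\bf 16} (1968), 1208--1222.
\item[{\rm [Zuc]}] D. Zuckerman, Linear degree extractors and the inapproximability of Max Clique and Chromatic Number, {\it Theory Comput.} {\bf 3} (2007), 103--128.
\end{description}

\end{document}
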